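\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rm}{\mathsf R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator*{\osc}{osc}

\title{\textbf{Boundary contacts and return probabilities for centred reflected random walks in orthants}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random walks with bounded jumps in the orthant $\mathbb N_0^d$, with zero drift in the interior and oblique reflection on the boundary. In the quarter plane the reflections are arbitrary. In higher dimension we require the usual semimartingale condition along the edges, but not at the vertex. We show that the long-time behaviour is governed by one real number $\alpha$, explicit when $d=2$. The number of boundary contacts up to time $n$ has five regimes, of orders $\sqrt n$, $\sqrt n\log n$, $n^{\alpha/2}$, $n/\log n$ and $n$, and we find the limit law in each of them. We also prove a local limit theorem, exact tail asymptotics for return times and for the stationary distribution, and a recurrence classification which includes the critical cases. The main tool is a polynomial rate in the approximation of the walk by reflected Brownian motion, valid for all completely-$\mathcal S$ reflection matrices.
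\end{abstract}

\section{Introduction and main results}

How often does a reflected random walk touch the boundary of its domain? Take first a nearest-neighbour walk on $\mathbb N_0$, reflected at $0$. If its drift is positive, the total number of contacts is a geometric variable. If it has no drift, the number of contacts before time $n$ is of order $\sqrt n$, with a half-normal limit, and an excursion lasts longer than $n$ with probability about $n^{-1/2}$. The reflection rule only affects the constants.

Hoang and Raschel \cite{HR} recently studied the first situation in the quarter plane, where they computed the law of the total number of contacts for two classes of models. The present paper treats the second situation, in every dimension. Here the reflection rule changes the exponents. For instance, let a simple random walk in the quarter plane, when on an axis, step towards the origin with probability $q$ and into the interior with probability $1-q$. We shall see that the number of contacts is of order $\sqrt n$ for $q<\frac12$, of order $\sqrt n\log n$ for $q=\frac12$, and of order $n^{(2/\pi)\arctan(q/(1-q))}$ for $\frac12<q<1$. We first place the question in its context.

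\paragraph{Centred walks in the quarter plane.}
Their recurrence was classified by Lyapunov function methods \cite{AFM,FMM}. The same methods give the critical moments of passage times, and upper and lower bounds on tails and on stationary probabilities \cite{AIM,AI97,AI99,MP}. Da Costa, Menshikov and Wade \cite{CMW} obtained a classification and power-law bounds for walks whose jumps are modified in layers along the axes, a setting which allows large negative jumps. Their definition of the effective reflection is the one used below. For small steps, generating functions are also accessible through boundary value problems \cite{FIM}. For general jumps and reflections we know of no asymptotic equivalent for return times or transition probabilities, even when $d=2$, and of no general recurrence classification when $d\ge3$.

\paragraph{Reflected Brownian motion.}
The exponent $\alpha$ was introduced by Varadhan and Williams \cite{VW} for Brownian motion in a wedge. That process is a semimartingale when $\alpha<1$ but not when $1\le\alpha<2$ \cite{Wi85}. For $0<\alpha<2$ its inverse local time at the vertex is stable of index $\alpha/2$ \cite{Wi87}. Kwon and Williams \cite{KwW} defined $\alpha$ for cones with a smooth cross-section. In orthants we rely on the semimartingale theory of \cite{RW,TW,Wi98}.

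\paragraph{Killed walks, queues and polymers.}
For centred walks \emph{killed} on leaving a cone, exact tail asymptotics and local limit theorems are due to Denisov and Wachtel \cite{DW15,DW19}. Our results are their counterparts under oblique reflection. The killed theory applies by duality to one reflected model, the Lindley recursion of queueing theory; see \cite{PW}, and \cite{KlW} for mirror reflection. Boundary contacts also give the energy in models of adsorbing polymers \cite{BOR}, and their limit laws are known for some quadrant models which factor into one-dimensional ones \cite{BKWW}.

\paragraph{Main results.}
Section~\ref{sec:model} describes the model, defines $\alpha$, and states Theorems~\ref{thm:contacts}--\ref{thm:llt}. They are summarised below. The second column is the normalisation in a limit theorem, and the third is an asymptotic equivalent, up to a constant factor.
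\[
\begin{array}{c|c|c|l}
 &\text{contacts before time }n&\PP_x(S_n=y)&\\ \hline
\alpha<0&\sqrt n&n^{\alpha/2-1}&\text{transient}\\
0\le\alpha<1&\sqrt n&n^{\alpha/2-1}&\text{null recurrent}\\
\alpha=1&\sqrt n\log n&n^{-1/2}&\text{null recurrent}\\
1<\alpha<2&n^{\alpha/2}&n^{\alpha/2-1}&\text{null recurrent}\\
\alpha=2&n/\log n&1/\log n&\text{null recurrent}\\
\alpha>2&n&1&\text{positive recurrent}
\end{array}
\]
For every $\alpha>0$ the return time $\tau$ satisfies $\PP(\tau>n)\sim c\,n^{-\alpha/2}$. Section~\ref{sec:faces} studies the walk near the faces of the orthant. Section~\ref{sec:vertex} studies it near the vertex and proves the theorems. Section~\ref{sec:examples} gives examples.

\paragraph{Comparison across scales.}
An invariance principle alone would determine these quantities only up to slowly varying factors. To remove them we need errors which are summable over dyadic scales. Two things stand in the way: harmonic functions of the limit process are not smooth at the edges, and the Skorokhod problem need not have a Lipschitz, or even a unique, solution. Proposition~\ref{prop:rate} nevertheless gives a polynomial rate, by induction on the codimension of the faces. The reason is that, near an edge, both processes forget their starting point faster than the errors accumulate. An induction on faces was used by Taylor and Williams \cite{TW} to prove uniqueness in law. The use of the Krein--Rutman theorem at a vertex comes from \cite{KwW,TW}.

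\section{Centred walks with oblique reflections}\label{sec:model}

\subsection{The model}

Let $d\ge2$ and $[d]=\{1,\dots,d\}$. We write $|x|$ for the supremum norm, $x_I=(x_i)_{i\in I}$, $B(x,r)$ for the open ball intersected with the state space, and $B_r=B(0,r)$. The letters $c,C$ denote constants depending on the model, which may change from line to line.

Let $(S_n)$ be a Markov chain on $\mathbb N_0^d$ with kernel $P$, such that:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For some integer $b\ge1$, the jumps are bounded by $b$ and the law of the jump from $x$ depends only on $(x_1\wedge b,\dots,x_d\wedge b)$ (\emph{partial homogeneity}).
\item\label{A2} The law $\mu$ of the jump when all $x_i\ge b$ has mean zero (\emph{no drift}).
\end{enumerate}
For $I\subset[d]$, the \emph{$I$-walk} lives on $\{x\in\mathbb Z^d:x_I\ge0\}$ and jumps as $S$ does when the coordinates outside $I$ are large. We denote it by $S$ as well. A state is \emph{enterable} if it can be reached in one step from a different state.
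\begin{enumerate}[label=(A\arabic*),start=3]
\item\label{A3} For every $I$, each enterable state of the $I$-walk is accessible from every state. For every $i$, the $\{i\}$-walk can reach $\{x_i=0\}$ from every state (\emph{irreducibility}).
\end{enumerate}
Taking $I=\emptyset$ shows that the covariance matrix $\Sigma$ of $\mu$ is invertible. We put $\LL=\frac12\sum\Sigma_{jk}\partial_j\partial_k$.

The coordinate $S^i$ of the $\{i\}$-walk is a Markov chain on $\mathbb N_0$ which hits $0$ almost surely. Let $m^i(t)\in\mathbb R^d$ be the mean jump of this walk at level $t$, so that $m^i(t)=0$ for $t\ge b$. The \emph{reflection vector} $v^i$ is the expected sum of the $m^i(S^i_n)$ over one excursion from level $0$. If the jump law is modified only on the faces, $v^i$ is simply the mean jump from the $i$th face. We will see that $v^i_i>0$.

Let $\Rm$ be the matrix with columns $v^1,\dots,v^d$. Recall that a square matrix is an \emph{$\mathcal S$-matrix} if it maps some positive vector to a positive vector, and is \emph{completely-$\mathcal S$} if all its principal submatrices are $\mathcal S$-matrices. We call $I$ \emph{regular} if it is empty or if the principal submatrix $\Rm_I$ is completely-$\mathcal S$.
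\begin{enumerate}[label=(A\arabic*),start=4]
\item\label{A4} Every proper subset of $[d]$ is regular (\emph{edge condition}).
\end{enumerate}
This condition is automatic when $d=2$. When $d\ge3$ it is a real restriction, and we do not treat walks which violate it. The set $[d]$ itself need not be regular. Assumptions \ref{A1}--\ref{A4} are in force from now on.

The numbers of contacts with the faces are
\[
Z_n=(Z^1_n,\dots,Z^d_n),\qquad Z^i_n=\#\{k<n:S^i_k=0\}.
\]

\subsection{Reflected Brownian motion and the exponent}

The continuous analogue of the $I$-walk is a solution of
\begin{equation}\label{eq:rbm}
W_t=z+X_t+\sum_{i\in I}v^iY^i_t,\qquad W^I_t\ge0.
\end{equation}
Here $X$ is a Brownian motion with covariance $\Sigma$ in a filtration to which $W$ and $Y$ are adapted. Each $Y^i$ is continuous and nondecreasing, starts from $0$, and increases only when $W^i=0$. We use three known facts about a regular set $I\neq\emptyset$.
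\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There is $\ell\in(0,\infty)^I$ with $\ell\cdot v^i_I>0$ for all $i\in I$ \cite{RW}.
\item\label{F2} Equation \eqref{eq:rbm} has a solution, the law of $(W,Y)$ is unique, and $W$ is strong Markov \cite{TW}. (The free coordinates are covered by reflecting them normally at hyperplanes which recede to infinity.)
\item\label{F3} Let $w=f+\Rm_Iy\ge0$ be c\`adl\`ag paths, where $y^i$ is nondecreasing and increases only when $w^i\le\delta$. On every interval, the oscillations of $w$ and $y$ are at most $C(\osc f+\delta)$ \cite[Thm~5.1]{Wi98}.
\end{enumerate}
For $I=[d]$, regular or not, and $z\ne0$, there is a solution, unique in law, up to the limit $\zeta$ of the exit times from the annuli $\{\delta<|z|<1/\delta\}$; see Lemma~\ref{lem:annulus}. A locally bounded Borel function $u$ on a relatively open set is \emph{$W$-harmonic} if $u(z)=\EE_zu(W_T)$ for every stopping time $T$ bounded by the exit time from a compact subset. A function on the lattice is \emph{harmonic} where $Pf=f$.

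\begin{proposition}\label{prop:alpha}
There is exactly one real number $\alpha=\alpha(\Sigma,\Rm)$ for which $[0,\infty)^d\setminus\{0\}$ carries a continuous $W$-harmonic function of the form
\[
U(z)=|z|^\alpha g(z/|z|)\ \text{ with }g>0\quad(\alpha\ne0),\qquad U(z)=\log|z|+g(z/|z|)\quad(\alpha=0).
\]
We have $\alpha<1$ if and only if $[d]$ is regular, and $\alpha=1$ if and only if $\ell^{\top}\Rm=0$ for some positive vector $\ell$.
\end{proposition}

When $d=2$ this is the Varadhan--Williams exponent (see Section~\ref{sec:plane}):
\begin{equation}\label{eq:alpha2}
\alpha=\frac{\theta_1+\theta_2}{\arccos\bigl(-\Sigma_{12}/\sqrt{\Sigma_{11}\Sigma_{22}}\bigr)},\qquad
\theta_i=\arctan\frac{\Sigma_{12}-\Sigma_{ii}\,v^i_{3-i}/v^i_i}{\sqrt{\det\Sigma}}.
\end{equation}
We have no closed formula in general for $d\ge3$, but Lemma~\ref{lem:test} locates $\alpha$ by means of test functions.

\subsection{Main results}

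For $0<s<1$, let $\mathcal M_s$ be a Mittag-Leffler variable, with moments $k!/\Gamma(1+ks)$. Let $\mathcal N$ be a standard Gaussian variable.

\begin{theorem}\label{thm:contacts}
If $\alpha<1$, then $Z_n/\sqrt n$ converges in law to $Y_1$, where $(W,Y)$ solves \eqref{eq:rbm} with $I=[d]$ and $z=0$. If $\alpha\ge1$, there is a vector $\mathbf c\in(0,\infty)^d$ such that
\[
\begin{array}{lll}
\alpha=1:& Z_n/(\sqrt n\log n)\to|\mathcal N|\,\mathbf c&\text{in law},\\
1<\alpha<2:& Z_n/n^{\alpha/2}\to\mathcal M_{\alpha/2}\,\mathbf c&\text{in law},\\
\alpha=2:& Z_n\log n/n\to\mathbf c&\text{in probability},\\
\alpha>2:& Z_n/n\to\mathbf c&\text{almost surely}.
\end{array}
\]
These limits hold for every starting point.
\end{theorem}

Fix an enterable state $o$ and let $\tau=\inf\{n\ge1:S_n=o\}$.

\begin{theorem}\label{thm:tail}
The walk is transient if $\alpha<0$, null recurrent if $0\le\alpha\le2$, and positive recurrent if $\alpha>2$. If $\alpha>0$, then for every $x$ the limit
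\[
V(x)=\lim_{n\to\infty}n^{\alpha/2}\,\PP_x(\tau>n)
\]
exists and is finite, $V(o)>0$, and $V(x)/U(x)$ has a finite positive limit as $|x|\to\infty$. If $\alpha>2$, the stationary probability of $\{|y|\ge r\}$ is equivalent to $c\,r^{2-\alpha}$ for some $c>0$.
\end{theorem}

\begin{theorem}\label{thm:llt}
Suppose that the free walk with step law $\mu$ is aperiodic and that $\alpha\le2$. There is an invariant measure $\mm_*$, positive on the enterable states, such that for all $x$ and $y$,
\[
n^{1-\alpha/2}\,\PP_x(S_n=y)\to\mm_*(y)\quad(\alpha<2),\qquad (\log n)\,\PP_x(S_n=y)\to\mm_*(y)\quad(\alpha=2).
\]
\end{theorem}

For $\alpha>2$, the probability $\PP_x(S_n=y)$ then converges to the stationary probability of $y$, by the ordinary renewal theorem.

\section{The walk near the faces}\label{sec:faces}

Throughout this section $S$ is an $I$-walk. Let $\theta(x,r)$ be its exit time from $B(x,r)$, and let $\sigma_r=\inf\{n\ge0:|S^I_n|\ge r\}$.

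Assumption \ref{A3} implies the following \emph{local accessibility}. For every $K$ there is $C$ such that, if $P(x,x')>0$, $x'\ne x$ and $|y-x|\le K$, then $x'$ can be reached from $y$ in at most $C$ steps. Indeed, along a sequence of counterexamples we could assume that $x'-x$ and $y-x$ are constant, and that each $x_i$, $i\in I$, is constant or tends to infinity. This contradicts \ref{A3} for the set of constant coordinates.

\subsection{Occupation estimates}

\begin{lemma}\label{lem:corrector}
There are $\vartheta\in(0,1)$ and bounded functions $\chi^i:\mathbb N_0\to\mathbb R^d$ with $\chi^i(0)=0$ and $t+\chi^i_i(t)\ge0$, having the following property. Put
\[
\widehat x=x+\sum_{i\in I}\chi^i(x_i),\qquad w_1(x)=\sum_{i\in I}\vartheta^{x_i},\qquad w_2(x)=\sum_{i,j\in I,\ i<j}\vartheta^{x_i+x_j}.
\]
Then $\Delta=\widehat S_1-\widehat S_0$ satisfies
\begin{equation}\label{eq:drift}
\EE_x\Delta=\sum_{i\in I}v^i\one_{\{x_i=0\}}+O(w_2(x)),\qquad \EE_x\Delta\Delta^\top=\Sigma+O(w_1(x)).
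\end{equation}
Moreover $v^i_i>0$.
\end{lemma}

\begin{proof}
For the $\{i\}$-walk started at level $t$, let $\chi^i(t)$ be the expected sum of the $m^i(S^i_n)$ before it hits level $0$. This is bounded, because the expected number of visits to the levels below $b$ before that time is bounded. For $t\ge b$, the function $\chi^i$ satisfies a linear recurrence with characteristic equation $\sum_k\mu(k)s^{k_i}=1$. The only root of modulus one is $1$, so $\chi^i(t)=\chi^i(\infty)+O(\vartheta^t)$ for some $\vartheta<1$.

For $I=\{i\}$, the first formula in \eqref{eq:drift} holds without error term, by a first-step decomposition. For general $I$ there are three cases. If no coordinate in $I$ is below $b$, the drift vanishes. If only $x_j$ is, the error comes from the increments of the other $\chi^i$, which are $O(\vartheta^{x_i+x_j})$. If two coordinates are below $b$, then $w_2(x)\ge c$. The second formula is proved in the same way.

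Finally, $h(t)=t+\chi^i_i(t)$ is bounded below, harmonic off $0$, and zero at $0$. Hence $h\ge0$ by Fatou's lemma. If $v^i_i=Ph(0)$ were zero, $h$ would vanish at all accessible levels, whereas it tends to infinity.
\end{proof}

\begin{lemma}\label{lem:occupation}
Let $I$ be regular.
\begin{enumerate}[label=(\alph*)]
\item Uniformly in $x$, with $\theta=\theta(x,r)$ and $r\to\infty$,
\[
\EE_x\theta=O(r^2),\qquad \EE_x\sum_{n<\theta}w_1(S_n)=O(r),\qquad \EE_x\sum_{n<\theta}w_2(S_n)=o(r).
\]
\item If $|I|\ge2$, there is $\beta\in(0,1)$ such that for all $x$ and $1\le\rho\le r$,
\[
\EE_x\#\{n<\sigma_r:|S^I_n|\le\rho\}\le C\rho^2(r/\rho)^\beta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being classical. If $x_i>2r+b$ for some $i\in I$, then (a) follows from (a) for $I\setminus\{i\}$. Otherwise $\theta\le\sigma_{3r+b}$. It is therefore enough to prove (a) with $\sigma_r$ in place of $\theta$.

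Let $I=\{i\}$, and let $h$ be as in the last proof. For large $t$, the submartingale $(h(S^i_n)-h(t))^+$ has drift at least $c$ at level $t$. Hence the expected number of visits to $t$ before $\sigma_r$ is at most $Cr$. By accessibility the same holds for the remaining levels. Summing over levels gives (a).

Let $|I|\ge2$. On $\mathbb R^I$ put $\|z\|=(z^\top\Sigma_I^{-1}z)^{1/2}$ and $N(z)=\ell\cdot z+\delta\|z\|$, with $\ell$ as in \ref{F1}. For small $\delta>0$ we have $v^i\cdot\nabla N\ge c$ for $i\in I$, while $\LL N=\delta(|I|-1)/(2\|z\|)$. If $\beta<1$ is close enough to $1$, the function $\Phi=(N^+)^\beta$ therefore satisfies
\[
\LL\Phi\ge c|z|^{\beta-2},\qquad v^i\cdot\nabla\Phi\ge c|z|^{\beta-1}
\]
in a conical neighbourhood of the orthant.

Let $s=|x_I|$ be large and $\theta=\theta(x,s/2)$. Until $\theta$ one coordinate in $I$ stays above $s/2$, so the induction hypothesis applies. Taylor's formula and \eqref{eq:drift} give
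\[
\EE_x\Phi(\widehat S^I_\theta)-\Phi(\widehat x_I)\ge cs^{\beta-2}\EE_x\theta+cs^{\beta-1}\EE_x|Z^I_\theta|-o(s^\beta).
\]
On the other hand,
\[
cs\le\EE_x|\widehat S_\theta-\widehat x|\le C(\EE_x\theta)^{1/2}+C\,\EE_x|Z^I_\theta|+o(s).
\]
So the expected gain in $\Phi$ is at least $cs^\beta$, provided $s\ge K$ for a suitable $K$. If $s<K$, we run the walk instead until $\sigma_{K'}$, with $K'$ so large that $\Phi$ gains at least $1$. This takes a bounded expected time.

Cut the path into successive pieces of these two kinds, and let $s_j$ be $1$ plus the norm of $S^I$ at the start of piece $j$. Summing over the pieces which start before $\sigma_r$, we get
\[
\EE_x\sum_js_j^\beta\le Cr^\beta.
\]
Given the past, piece $j$ contributes $O(s_j^2)$, $O(s_j)$ and at most $\varepsilon s_j+C_\varepsilon$ to the three quantities in (a), for any $\varepsilon>0$. Since $s_j\le r+1$ and $\beta<1$, this proves (a). A piece which meets $\{|x_I|\le\rho\}$ has $s_j\le C\rho$, hence $s_j^2\le C\rho^{2-\beta}s_j^\beta$. This proves (b).
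\end{proof}

\subsection{Invariance principle and Harnack inequality}

\begin{lemma}\label{lem:ip}
Let $I$ be regular and $S_0=x_r$, with $x_r/r\to z$. Then $r^{-1}(S_{\lfloor r^2t\rfloor},Z^I_{\lfloor r^2t\rfloor})_{t\ge0}$ converges in law to the solution $(W,Y)$ of \eqref{eq:rbm}.
\end{lemma}

\begin{proof}
We follow the scheme of \cite{Wi98}. By \eqref{eq:drift},
\[
S_n=x_r+M_n+\sum_{i\in I}v^iZ^i_n+O\Bigl(1+\sum_{k<n}w_2(S_k)\Bigr),
\]
where $M$ is a martingale with bounded increments and bracket $n\Sigma+O(\sum_{k<n}w_1(S_k))$. Up to $\theta(x_r,Ar)$, both error terms are negligible after scaling, by Lemma~\ref{lem:occupation}. Then \ref{F3} and Doob's inequality give $\PP(\theta(x_r,Ar)\le tr^2)\le Ct/A^2+o(1)$, so the stopping can be removed. The rescaled martingale converges to Brownian motion, and \ref{F3} gives tightness of $(S,Z^I)$, with continuous limits. The martingale property passes to the limit in the joint filtration. Every limit point thus solves \eqref{eq:rbm}, and \ref{F2} concludes.
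\end{proof}

The cube $D(x,\rho)=x+[\rho,2\rho]^d$ lies at distance at least $\rho$ from the faces.

\begin{lemma}\label{lem:minor}
Let $I$ be regular. There are $c,\rho_0>0$ such that, for $\rho\ge\rho_0$, $|x'-x|\le4\rho$ and $\rho^2\le n\le2\rho^2$,
\[
\PP_{x'}\bigl(S_n\in D(x,\rho),\ \theta(x,5\rho)>n\bigr)\ge c.
\]
If $\mu$ is aperiodic, then $\PP_{x'}(S_n=y,\ \theta(x,5\rho)>n)\ge c\rho^{-d}$ for every lattice point $y\in D(x,\rho)$.
\end{lemma}

\begin{proof}
By the occupation formula, $W$ spends no time on the faces. Away from them it is a Brownian motion. It can therefore enter the interior at once, and then follow any interior path closely, with positive probability.

It suffices to prove the bounds along a subsequence of any sequence of data with $\rho\to\infty$. Drop from $I$ the indices with $x_i/\rho\to\infty$ and translate the free coordinates. We may then assume that all the rescaled data converge, and Lemma~\ref{lem:ip} gives the first bound. For a small fixed $\delta$ and $k=\lfloor\delta\rho^2\rfloor$, it also shows that with probability at least $c$ the walk is within $\sqrt k$ of $y$ at time $n-k$ and has not left $B(x,5\rho)$. The local limit theorem for the free walk, with its Gaussian upper bound, gives probability at least $c\rho^{-d}$ of then being at $y$ after $k$ steps without leaving $B(y,\rho/2)$.
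\end{proof}

The lazy kernel $(P+\mathrm{Id})/2$ satisfies our assumptions and has the same harmonic functions as $P$. In statements about harmonic functions we may thus assume aperiodicity.

We call \emph{$\rho$-step} the part of the path between a stopping time, at which the walk is at some $y$, and the next exit from $B(y,\rho)$. By Lemma~\ref{lem:minor}, such a step lasts at least $c\rho^2$ with conditional probability at least $c$. Hence, for a sequence of disjoint $\rho$-steps,
\begin{equation}\label{eq:count}
\EE[\text{number of steps}]\le C\rho^{-2}\,\EE[\text{total duration}].
\end{equation}
For the same reason, the expected number of steps started before time $n$ is at most $C(1+n/\rho^2)$. In particular $\EE_x|S_n-x|\le C\sqrt n$ when $I$ is regular.

\begin{lemma}\label{lem:harnack}
Let $I$ be regular. There is $\gamma>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
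\item If $f$ is harmonic on $B(x,R)$ and $1\le\rho\le R$, then $\osc_{B(x,\rho)}f\le C(\rho/R)^\gamma\osc_{B(x,R)}f$. The same holds for $W$-harmonic functions, for all $0<\rho\le R$.
\item If $\mu$ is aperiodic, the transition probabilities satisfy, for $n\le k\le2n$,
\[
|p_k(x,y)-p_n(x',y)|\le C\Bigl(\frac{k-n+|x-x'|^2}{n}\Bigr)^{\gamma/2}\sup_{x''}p_{\lfloor n/2\rfloor}(x'',y).
\]
\item If $R$ is large and $f\ge0$ is harmonic on $B(x_0,20R)$, then $\max_{B(x_0,R)}f\le C\min_{B(x_0,R)}f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_{k+1}=Pf_k$ and let $\rho\ge\rho_0$ be an integer. For $n-\rho^2\le k\le n$ and $|x'-x|\le4\rho$, represent $f_k(x')$ by running the walk for $k-n+2\rho^2$ steps, stopped at $\theta(x,5\rho)$. By Lemma~\ref{lem:minor}, all these representations have in common a component of mass $c$, uniform on $D(x,\rho)$. So the oscillation on $[n-\rho^2,n]\times B(x,4\rho)$ is at most $1-c$ times the oscillation on $[n-2\rho^2,n]\times B(x,6\rho)$. Iteration gives (a) and (b). The bound of Lemma~\ref{lem:minor} passes to $W$ by Lemma~\ref{lem:ip}, so the same proof applies to $W$.

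For (c), fix $x_*\in B(x_0,R)$ and let $A(x,\rho)$ be the average of $f$ over $D(x,\rho)$. Lemma~\ref{lem:minor} gives $f(x')\ge cA(x,\rho)$ for $|x'-x|\le4\rho$, hence $A(x,2\rho)\ge cA(x,\rho)$. Doubling $\rho$ until it exceeds $R$, we find $p$ such that
\[
A(x,\rho)\le C(R/\rho)^pf(x_*),\qquad x\in B(x_0,2R),\quad\rho_0\le\rho\le R.
\]
Let $M(t)=\max_{B(x_0,t)}f$. Local accessibility gives $f(x)\le CA(x,\rho_0)$, so $M(2R)\le CR^pf(x_*)$. Lemma~\ref{lem:minor} also gives
\[
M(t)\le(1-c)M(t+6\rho)+C(R/\rho)^pf(x_*),\qquad t\le2R.
\]
Choose $\kappa<1$ with $\kappa^p>1-c$. Starting from $t=R$, apply this inequality with the radii $(1-\kappa)\kappa^jR/6$, $j=0,1,\dots$, as long as they exceed $\rho_0$. The last terms form a convergent geometric series. If $J$ radii are used, then $R\le C\kappa^{-J}$, so the remainder $(1-c)^JM(2R)$ is at most $Cf(x_*)$ as well.
\end{proof}

The next two lemmas concern the walk in the whole orthant. By \ref{A4}, in each ball $B(x,|x|/2)$ with $|x|$ large it agrees with an $I$-walk for a regular $I$. Chaining Lemma~\ref{lem:harnack}(c) shows that, for large $r$, a nonnegative harmonic function on $\{r/2<|x|<2r\}$ has comparable values on $\{2r/3\le|x|\le3r/2\}$. We refer to this as the Harnack inequality. Put $\partial B_r=\{r\le|x|<r+b\}$ and $\overline B_r=B_r\cup\partial B_r$.

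\begin{lemma}\label{lem:annulus}
Fix $\delta\in(0,1)$. The exit time from $\{\delta r<|x|<r/\delta\}$ satisfies the bounds of Lemma~\ref{lem:occupation}(a). Equation \eqref{eq:rbm} with $I=[d]$ and $z\ne0$ has a solution up to $\zeta$. It is unique in law, strong Markov and invariant under Brownian scaling. Lemma~\ref{lem:ip} holds for the processes stopped on leaving an annulus, jointly with the exit times.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:minor} a bounded number of times, with $\rho$ a small multiple of $r$. Each application increases all coordinates by at least $\rho$. So the walk leaves the annulus within time $Cr^2$ with probability at least $c$, and the mean exit time is $O(r^2)$. By \eqref{eq:count}, the path is covered by a bounded expected number of $\rho$-steps, and Lemma~\ref{lem:occupation}(a) applies to each of them.

On $\{z_i>0\}$, equation \eqref{eq:rbm} is the equation for the regular set $[d]\setminus\{i\}$. Existence follows by concatenation. Uniqueness follows by localisation, since a stopped solution can be prolonged to a solution for that set. Uniqueness gives the Markov and scaling properties. The proof of Lemma~\ref{lem:ip} then applies, with \ref{F3} used on each $\rho$-step.

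For the exit times we need that $W$, started at $z\ne0$, immediately visits both sides of the sphere through $z$. On small scales $W-z$ is the scale-invariant process for the set $\{i:z_i=0\}$, which charges every open subset of its state space. So each side has probability bounded below at small times, and Blumenthal's law concludes.
\end{proof}

\begin{lemma}\label{lem:ratio}
After decreasing $\gamma$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Let $F$ and $q$ vanish on a set $A\subset B_\rho$ and be harmonic on $B_R\setminus A$, with $|F|\le q$ on $\partial B_R$. For every large $r\in[4\rho,R]$ there is $\kappa\in[-1,1]$ such that $|F-\kappa q|\le C(r/R)^\gamma q$ on $\overline B_r$.
\item If $F$ and $q>0$ are harmonic outside a finite set and $F/q$ is bounded there, then $F/q$ has a limit at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $\kappa_1q\le F\le\kappa_2q$ on $\overline B_t$. At a given point of $\partial B_{t/2}$, one of $F-\kappa_1q$ and $\kappa_2q-F$ is at least $(\kappa_2-\kappa_1)q/2$. By the Harnack inequality it is at least $c(\kappa_2-\kappa_1)q$ on $\partial B_{t/2}$, and then on $\overline B_{t/2}$ by the maximum principle. Iterate from $t=R$.

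(b) Let $\kappa=\liminf F/q$ and $\delta>0$. The function $F-(\kappa-\delta)q$ is positive near infinity, and is at most $2\delta q$ along a sequence tending to infinity. It is then at most $C\delta q$ on the shells through these points, and hence between these shells.
\end{proof}

\subsection{A polynomial rate of approximation}

\begin{proposition}\label{prop:rate}
Let $I$ be regular. There is $\varepsilon>0$ such that, for large $R$, every state $x$, every $W$-harmonic function $u$ on $B(x,2R)$, and every stopping time $T\le\theta(x,R)$,
\[
|\EE_xu(S_T)-u(x)|\le CR^{-\varepsilon}\osc_{B(x,2R)}u.
\]
\end{proposition}

\begin{proof}
We may assume $0\le u\le1$. Translations in the free coordinates preserve $W$-harmonicity. Applying Lemma~\ref{lem:harnack}(a) repeatedly to difference quotients, as in \cite[Sec.~5.3]{CC}, we see that $u$ is smooth in the free coordinates. Its derivatives of order $j$ in these coordinates are $W$-harmonic, and are $O(R^{-j})$ on $B(x,7R/4)$. We now use induction on $|I|$, for all dimensions and all models at once.

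\medskip\noindent\emph{Step 1: at most one face.}
Off the faces $u$ is smooth and $\LL u=0$. If $I=\{1\}$, this equation reads
\[
\partial_1\Bigl(\Sigma_{11}\partial_1u+2\sum_{j>1}\Sigma_{1j}\partial_ju\Bigr)=-\sum_{j,k>1}\Sigma_{jk}\partial_j\partial_ku=O(R^{-2}).
\]
Integrating from the interior gives $\partial_1u=O(R^{-1})$ up to the face. We apply this to the free derivatives of $u$ and use the equation again. It follows that $u$ is smooth up to the face, and that all its derivatives of order $j$ are $O(R^{-j})$ on $B(x,3R/2)$. It\^o's formula then gives $v^1\cdot\nabla u=0$ on the face. By Lemma~\ref{lem:corrector}, the drift of $u(\widehat S_n)$ is $O(R^{-2}w_1(S_n)+R^{-3})$. Lemma~\ref{lem:occupation}(a) gives the claim with $\varepsilon=1$. The last argument also covers $I=\emptyset$.

\medskip
From now on $|I|\ge2$. The induction hypothesis provides $\varepsilon_0>0$ such that
\begin{equation}\label{eq:far}
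|\EE_yu(S_{T'})-u(y)|\le C\rho^{-\varepsilon_0}\qquad\text{if }|y_I|\ge4\rho\text{ and }T'\le\theta(y,\rho),
\end{equation}
whenever $\rho$ is large and $u$ is $W$-harmonic on $B(y,2\rho)$.

\medskip\noindent\emph{Step 2: $I=[d]$ and $x=0$.}
Put $f(y)=\EE_yu(S_{\sigma_R})$. We show that, for some $\varepsilon_1>0$,
\begin{equation}\label{eq:vertexrate}
|f-u|\le CR^{-\varepsilon_1}\quad\text{at the lattice points of }\overline B_R.
\end{equation}
Let $\rho=R^{1-\eta}$, with $\eta>0$ small. Let $T'$ be the first time the walk is in $B_\rho$ or outside $B_R$, and let $q(y)=\PP_y(|S_{T'}|\ge R)$. Cut the path into $(\rho/4)$-steps. By \eqref{eq:count}, \eqref{eq:far} and Lemma~\ref{lem:occupation}(a), both $g=f$ and $g=u$ satisfy
\begin{equation}\label{eq:almost}
|g(y)-\EE_yg(S_{T'})|\le e,\qquad\text{where } e=C(R/\rho)^2\rho^{-\varepsilon_0}+CR^{-\gamma}.
\end{equation}
The term $CR^{-\gamma}$ ensures that $u$ varies by at most $e$ over a lattice cell.

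Let $\omega_g(t)$ be the maximum of $|g-g(0)|$ over the lattice points of $\overline B_t$. Put $r=\Lambda\rho$ with $\Lambda\ge4$, and $q_*=\max_{\overline B_r}q$. By the maximum principle and the Harnack inequality, $q\ge cq_*$ on $\partial B_r$. Apply Lemma~\ref{lem:ratio}(a) to $F(y)=\EE_y[g(S_{T'})-g(0);\,|S_{T'}|\ge R]$. With \eqref{eq:almost}, this gives a number $\kappa$ such that
\[
|g-g(0)-\kappa q|\le C(r/R)^\gamma q_*+\omega_g(\rho)+e\quad\text{on }\overline B_r.
\]
Now $f(0)$ is an average of values of $f$ on $\partial B_r$, and $u(0)$ is an average of values of $u$ on the sphere of radius $r$. So $\partial B_r$ contains a lattice point where $g-g(0)\le e$, and one where $g-g(0)\ge-e$. This bounds $|\kappa|q_*$, and we obtain
\[
\omega_g(r)\le C\bigl((r/R)^\gamma q_*+\omega_g(\rho)+e\bigr),
\]
with $C$ independent of $\Lambda$. By Lemma~\ref{lem:harnack}(a), $\omega_g(\rho)\le C\Lambda^{-\gamma}(\omega_g(r)+e)$. Fixing $\Lambda$ large, we conclude that
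\begin{equation}\label{eq:flat}
\omega:=\omega_f(r)+\omega_u(r)\le C\bigl((\rho/R)^\gamma q_*+e\bigr).
\end{equation}

Let $\Delta=f(0)-u(0)$. Since $f=u$ on $\partial B_R$, \eqref{eq:almost} gives
\[
|f-u-\Delta(1-q)|\le\omega+e\quad\text{on }B_R.
\]
At a point of $\overline B_r$ where $q=q_*$ we also have $|f-u-\Delta|\le\omega$. Hence $|\Delta|q_*\le2\omega+e$, and by \eqref{eq:flat},
\[
|f-u|\le C\bigl((\rho/R)^\gamma+e/q_*\bigr)\quad\text{on }B_R.
\]
Finally, $q\ge c$ near the point $(R/2,\dots,R/2)$. Applying the Harnack inequality $O(\log(R/\rho))$ times gives $q_*\ge c(\rho/R)^p$, with $p$ independent of $\eta$. For small $\eta$ this proves \eqref{eq:vertexrate}.

\medskip\noindent\emph{Step 3: the general case.}
Let $\rho=R^{1-\eta}$, with a new small $\eta$. Consider a state $y\in B(x,R)$ with $|y_I|<4\rho$. Let $H$ be the first time at which $|W^I|=12\rho$, and put
\[
\widetilde u(z_I)=\EE_z\,u(W^I_H,y_{[d]\setminus I}).
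\]
This function is harmonic for the process $W^I$ on the ball of radius $12\rho$. It\^o's formula for $\ell\cdot W^I$ and for its square gives $\EE|Y_H|\le C\rho$ and $\EE H\le C\rho^2$. So the maximal displacement of the free coordinates up to time $H$ has mean $O(\rho)$, and it exceeds $R/2$ with probability $O(\rho/R)$. The free derivatives of $u$ are $O(1/R)$, and therefore
\[
|u(z)-\widetilde u(z_I)|\le C\rho/R,\qquad z\in B(y,2\rho).
\]
The projection $S^I$ is a walk in $\mathbb N_0^I$ which satisfies our assumptions, and whose full index set is regular. We apply \eqref{eq:vertexrate} to it and to $\widetilde u$, with radius $6\rho$. Optional stopping gives
\begin{equation}\label{eq:near}
|\EE_yu(S_{T'})-u(y)|\le C\rho/R+C\rho^{-\varepsilon_1},\qquad T'\le\theta(y,\rho).
\end{equation}

Cut the path into $\rho$-steps. By \eqref{eq:count} and Lemma~\ref{lem:occupation}, the expected number of steps started before $T$ is $O((R/\rho)^2)$. The expected number of those started in $\{|y_I|<4\rho\}$ is $O((R/\rho)^\beta)$. Summing \eqref{eq:far} and \eqref{eq:near}, with the last step truncated at $T$, we get
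\[
|\EE_xu(S_T)-u(x)|\le C(R/\rho)^2\rho^{-(\varepsilon_0\wedge\varepsilon_1)}+C(\rho/R)^{1-\beta}.
\]
For small $\eta$, both terms are negative powers of $R$.
\end{proof}

\section{The walk near the vertex}\label{sec:vertex}

In this section $I=[d]$.

\subsection{Construction of the exponent}

Let $\mathbb S=\{z\ge0:|z|=1\}$ and let $H$ be the exit time of $W$ from $\{1/2<|z|<2\}$. For real $s$, define an operator on $C(\mathbb S)$ by
\[
T_sg(z)=\EE_z\bigl[|W_H|^s\,g(W_H/|W_H|)\bigr].
\]
It is compact, by Lemma~\ref{lem:harnack}(a). It maps nonzero nonnegative functions to positive ones, because $W$ can follow any interior path. By the Krein--Rutman theorem, its spectral radius $\lambda(s)$ is a simple eigenvalue with a positive eigenfunction $g_s$, and both depend analytically on $s$.

By H\"older's inequality, $\lambda(s)=\lim\|T_s^n1\|^{1/n}$ is log-convex. Moreover $\lambda(0)=1$ and $\lambda(s)\ge c2^{|s|}$. The equation $\lambda(s)=1$ thus has exactly two roots, counted with multiplicity. One of them is $0$, and we call the other $\alpha$.

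\begin{lemma}\label{lem:test}
Let $s>0$, and let $\varphi$ be positive, $C^2$ and homogeneous of degree $s$ on $[0,\infty)^d\setminus\{0\}$. Consider the function $\LL\varphi$ and the restrictions of $v^i\cdot\nabla\varphi$ to $\{z_i=0\}$, $i\in[d]$. If they all vanish, then $\alpha=s$. Otherwise, $\alpha<s$ if they are all nonnegative, and $\alpha>s$ if they are all nonpositive.
\end{lemma}

\begin{proof}
With positive probability, $W$ spends time in any given open part of the annulus before $H$, and accumulates local time on any given open part of a face within it. By It\^o's formula, $T_s\varphi-\varphi$ is therefore zero, positive or negative on $\mathbb S$ in the three cases. The same is then true of $\lambda(s)-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
Suppose $\alpha\ne0$. Define $U_0(2^mz)=2^{m\alpha}g_\alpha(z)$ for $z\in\mathbb S$ and $m\in\mathbb Z$, and extend $U_0$ harmonically between consecutive spheres. The identity $T_\alpha g_\alpha=g_\alpha$ shows that $U_0$ is also $W$-harmonic across the spheres. Then $U(z)=\int_1^2t^{-\alpha}U_0(tz)\,dt/t$ is $W$-harmonic, positive and homogeneous of degree $\alpha$.

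Suppose $\alpha=0$, so that $\lambda'(0)=0$. Differentiating $T_sg_s=\lambda(s)g_s$ at $0$, with $g_0=1$, gives a function $\dot g$ such that $\dot g(z)=\EE_z[\log|W_H|+\dot g(W_H/|W_H|)]$. We now start from $U_0(2^mz)=m\log2+\dot g(z)$, and average $U_0(tz)-\log t$ over $[1,2]$ with respect to $dt/t$.

Conversely, a positive $W$-harmonic function of degree $s\ne0$ forces $\lambda(s)=1$. A logarithmic one forces $\lambda'(0)=0$, as one sees by integrating against the invariant law of $T_0$. This proves uniqueness.

If $[d]$ is regular, \ref{F1} and Lemma~\ref{lem:test} with $\varphi(z)=\ell\cdot z$ give $\alpha<1$. If not, then $\Rm$ is not an $\mathcal S$-matrix, by \ref{A4}. Ville's theorem of the alternative gives a nonzero $\ell\ge0$ with $\ell^\top\Rm\le0$. The principal submatrix on the support of $\ell$ is not an $\mathcal S$-matrix, so this support is $[d]$. Lemma~\ref{lem:test} now gives $\alpha=1$ if $\ell^\top\Rm=0$, and $\alpha>1$ otherwise.
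\end{proof}

\subsection{The potential kernel}

Let $\tau^0=\inf\{n\ge0:S_n=o\}$.

\begin{proposition}\label{prop:kernel}
The walk is recurrent if and only if $\alpha\ge0$. There are a function $a$ and constants $c_1,c_2$, with $c_2=0$ unless $\alpha=0$, such that
\[
Pa-a=\one_{\{o\}},\qquad a(x)=c_1U(x)+c_2+o(|x|^\alpha)\quad(|x|\to\infty).
\]
If $\alpha<0$, then $a<0$ and $c_1<0$. If $\alpha\ge0$, then $a\ge0$, $a(o)=0$ and $c_1>0$. If $\alpha>0$, then uniformly in $x$ and $t\ge1$,
\begin{equation}\label{eq:green}
\EE_x\#\{n<\tau:t\le|S_n|<2t\}\le Ct^2,\qquad \EE_x\#\{n<\tau:t\le|S_n|<2t,\ S^i_n=0\}\le Ct.
\end{equation}
\end{proposition}

\begin{proof}
A \emph{radial step} from $x$ runs until the exit time $\theta$ from $\{\Lambda^{m-1}<|y|<\Lambda^{m+1}\}$, where $m$ is the integer nearest to $\log_\Lambda|x|$. Fix $\Lambda$ so large that such a step multiplies $U$ by a factor outside $[\frac12,2]$ if $\alpha\ne0$, and changes $U$ by at least $1$ if $\alpha=0$. A radial step is covered by a bounded expected number of $c|x|$-steps. Proposition~\ref{prop:rate}, for the proper subsets of $[d]$, therefore gives
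\[
\EE_xU(S_\theta)-U(x)=O(|x|^{\alpha-\varepsilon}).
\]
Choose $\eta\in(0,\varepsilon)$, with $\eta<\alpha$ if $\alpha>0$. Let $\psi=U^{1-\eta/\alpha}$ if $\alpha\ne0$, and $\psi=e^{-\eta U}$ if $\alpha=0$. Then $\psi\asymp|x|^{\alpha-\eta}$. As a function of $U$, $\psi$ is strictly concave if $\alpha>0$ and strictly convex otherwise. Put $\varsigma=-1$ in the first case and $\varsigma=1$ in the second. For large $|x|$ we obtain
\begin{equation}\label{eq:psi}
\varsigma\bigl(\EE_x\psi(S_\theta)-\psi(x)\bigr)\ge c\psi(x),\qquad \EE_xU(S_\theta)-U(x)=o(\psi(x)).
\end{equation}
Let $r$ be a large power of $\Lambda$, let $\tau_r=\inf\{n:|S_n|\le r\}$, and let $|x|\ge\Lambda r$. Along successive radial steps and up to $\tau_r$, the process $U+\varsigma\psi$ is a submartingale and $U-\varsigma\psi$ is a positive supermartingale. If $R$ is a large power of $\Lambda$, then $\tau_r\wedge\sigma_R$ is the end of a radial step.

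\emph{Case $\alpha<0$.} The supermartingale shows that $\PP_x(\tau_r<\infty)\to0$ as $|x|\to\infty$, so the walk is transient. The two inequalities together give
\[
U_r(x):=\EE_x[U(S_{\tau_r});\tau_r<\infty]=U(x)\bigl(1+O(r^{-\eta})\bigr).
\]
The Green function $G(\cdot,o)$ and $U_r$ are harmonic near infinity, and both are comparable to $\PP_x(\tau_r<\infty)$. By Lemma~\ref{lem:ratio}(b), their ratio has a positive limit. Since $r$ is arbitrary, so has $G(\cdot,o)/U$. Take $a=-G(\cdot,o)$.

\emph{Case $\alpha\ge0$.} The two inequalities now give
\begin{equation}\label{eq:stretch}
|\EE_xU(S_{\tau_r\wedge\sigma_R})-U(x)|\le\psi(x)+Cr^{-\eta}.
\end{equation}
Since $U\to\infty$, letting $R\to\infty$ proves recurrence. Put $U(0)=0$. Cut the path up to $\tau^0\wedge\sigma_R$ into single jumps from points of $B_{\Lambda r}$, and stretches which start outside $B_{\Lambda r}$ and end as in \eqref{eq:stretch}. The expected number of visits to $B_{\Lambda r}$ before $\tau^0$ is bounded. Hence, for $x\ne0$ and all large $R$,
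\[
\EE_x[U(S_{\sigma_R});\sigma_R<\tau^0]=U(x)+O(1+\psi(x)),
\]
with a uniform constant. Let $h$ be a pointwise subsequential limit of the left side as $R\to\infty$. It is nonnegative, harmonic off $o$, zero at $o$, and tends to infinity. So $Ph(o)>0$, and we take $a=h/Ph(o)$. For $\alpha>0$ it has the required asymptotics.

For $\alpha=0$ we must still show that the bounded function $h-U$ converges at infinity. Let $U_r$ be a subsequential limit of $\EE_xU(S_{\tau_r\wedge\sigma_R})$. It is harmonic near infinity, where it equals $U+O(r^{-\eta})$. By Lemma~\ref{lem:ratio}(b) with $q=1$, the function $h-U_r$ converges at infinity. Since $r$ is arbitrary, so does $h-U$.

Finally let $\alpha>0$. By \eqref{eq:psi} and the same decomposition, the sum of $\psi$ over the starting points of the radial steps before $\tau$ has mean $O(1+\psi(x))$. In \eqref{eq:green} we may assume that $t\le|x|<2t$, by the Markov property. The expected number of radial steps which meet this annulus is then bounded, and Lemma~\ref{lem:annulus} applies to each of them.
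\end{proof}

\subsection{Proof of Theorem~\ref{thm:tail}}

For $\alpha\ge0$, $r$ large and $|x|<r$, optional stopping gives $Pa(x)=\EE_x[a(S_{\sigma_r});\sigma_r<\tau]$. If $\alpha=0$, then $\PP_o(\sigma_r<\tau)\asymp1/\log r$. The jumps being bounded, $\EE_o\tau=\infty$, and the walk is null recurrent. In the rest of this subsection $\alpha>0$. Then
\begin{equation}\label{eq:ruin}
\PP_x(\sigma_r<\tau)\asymp Pa(x)\,r^{-\alpha},\qquad \PP_x(\sigma_r\wedge\tau>t)\le Ce^{-ct/r^2}.
\end{equation}
The second bound holds because $\sup_x\EE_x(\sigma_r\wedge\tau)\le Cr^2$, by \eqref{eq:green}.

\paragraph{Long excursions.}
Let $x_r/r\to z\ne0$. By \eqref{eq:ruin}, the walk from $x_r$ reaches norm $r/\delta$ before $\tau$ with probability $O(\delta^\alpha)$. From norm at most $\delta r$, it reaches norm $\sqrt\delta\,r$ before $\tau$ with probability $O(\delta^{\alpha/2})$, and the mean time until this happens or $\tau$ occurs is $O(\delta r^2)$. Lemma~\ref{lem:annulus} therefore extends to the whole path up to $\tau$. Precisely, $\tau/r^2$ converges in law to $\zeta$, which is finite and positive, jointly with the rescaled path and with its contacts outside any neighbourhood of the vertex.

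\begin{lemma}\label{lem:entrance}
There is a finite nonzero measure $\nu$ on $\mathbb S$ such that, for every $x$, the measures $r^\alpha\PP_x(\sigma_r<\tau,\ S_{\sigma_r}/r\in\cdot\,)$ converge weakly to $Pa(x)\,\nu$.
\end{lemma}

\begin{proof}
For $\varphi$ bounded and continuous, let $F_r(x)=\EE_x[\varphi(S_{\sigma_r}/r);\sigma_r<\tau^0]$. We have $r^\alpha|F_r|\le Ca$ on $\partial B_r$. Lemma~\ref{lem:ratio}(a) gives numbers $\kappa_{r,\delta}$ such that
\[
|r^\alpha F_r-\kappa_{r,\delta}\,a|\le C\delta^\gamma a\quad\text{on }\overline B_{\delta r}.
\]
At $x_r=\lfloor\delta r\rfloor(1,\dots,1)$, both $F_r(x_r)$ and $r^{-\alpha}a(x_r)$ converge, the latter to a positive number. So the limit points of $\kappa_{r,\delta}$, as $r\to\infty$, lie in an interval of length $C\delta^\gamma$. Letting $\delta\to0$ shows that $r^\alpha F_r$ converges pointwise to a multiple of $a$. It remains to apply $P$. The limit measure is nonzero by \eqref{eq:ruin}.
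\end{proof}

\paragraph{The tail of $\tau$.}
Let $\kappa=\sup_{t>0}t^{\alpha/2}\PP_\nu(\zeta>t)\in(0,\infty]$, and take $r=\delta\sqrt n$. Considering the event $\{\tau-\sigma_r>n\}$ gives, for every $\delta>0$,
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty} n^{\alpha/2}\PP_x(\tau>n)\ge Pa(x)\,\delta^{-\alpha}\PP_\nu(\zeta>\delta^{-2}).
\end{equation}
For the upper bound let $\delta<1$. Put $r_j=2^{-j}r$ for $0\le j\le J$, where $r_J$ is bounded but exceeds $|x|$ and $|o|$. Suppose $\sigma_r\wedge\tau>\delta n$. Then either $\sigma_{r_J}\wedge\tau>2^{-J}\delta n$, or for some $j<J$ we have $\sigma_{r_{j+1}}<\tau$ and $\sigma_{r_j}\wedge\tau-\sigma_{r_{j+1}}>2^{-j-1}\delta n$. By \eqref{eq:ruin},
\[
\PP_x(\sigma_r\wedge\tau>\delta n)\le C_x\sum_{j\ge0}(2^{-j}r)^{-\alpha}e^{-c2^j/\delta}\le C_xr^{-\alpha}e^{-c/\delta}.
\]
Consequently,
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty} n^{\alpha/2}\PP_x(\tau>n)\le C_x\delta^{-\alpha}e^{-c/\delta}+Pa(x)\,\delta^{-\alpha}\PP_\nu\bigl(\zeta\ge(1-\delta)\delta^{-2}\bigr).
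\end{equation}
The right side is finite and $Pa(o)=1$, so \eqref{eq:lower} shows that $\kappa<\infty$. The last term of \eqref{eq:upper} is at most $Pa(x)(1-\delta)^{-\alpha/2}\kappa$. Let $\delta\to0$ in \eqref{eq:upper} and take the supremum over $\delta$ in \eqref{eq:lower}. We find $V=\kappa\,Pa$. In particular, $\EE_o\tau<\infty$ if and only if $\alpha>2$.

\paragraph{The invariant measure.}
Let $\mm(y)=\EE_o\#\{n<\tau:S_n=y\}$. By \eqref{eq:green} and \eqref{eq:ruin},
\begin{equation}\label{eq:mbound}
\mm(t\le|y|<2t)\le Ct^{2-\alpha},\qquad \mm(t\le|y|<2t,\ y_i=0)\le Ct^{1-\alpha}.
\end{equation}
Let $\varphi\ge0$ be continuous, with compact support in $(1,\infty)$. Lemma~\ref{lem:entrance} gives
\begin{align*}
r^{\alpha-2}\sum_y\mm(y)\varphi(|y|/r)&\to\EE_\nu\int_0^\zeta\varphi(|W_t|)\,dt,\\
r^{\alpha-1}\sum_{y:\,y_i=0}\mm(y)\varphi(|y|/r)&\to\EE_\nu\int_0^\zeta\varphi(|W_t|)\,dY^i_t.
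\end{align*}
To justify the convergence of expectations, note that \eqref{eq:green} is uniform in $x$. By the Markov property, the rescaled additive functionals therefore have bounded second moments. Both limits are positive if $\varphi\ne0$. Replacing $r$ by a multiple of $r$ shows that they are homogeneous, hence proportional to $\int\varphi(t)t^{1-\alpha}dt$ and $\int\varphi(t)t^{-\alpha}dt$ respectively.

With \eqref{eq:mbound}, this gives $\mm(|y|\ge r)\sim cr^{2-\alpha}$ for $\alpha>2$, and completes the proof of Theorem~\ref{thm:tail}. Summing over dyadic annuli, it also gives constants $c_i'>0$ such that
\begin{equation}\label{eq:mlog}
\mm(|y|<r,\ y_i=0)\sim c_i'\log r\qquad\text{if }\alpha=1.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:llt}}

The probability of being at a state which is not enterable decays exponentially. Since $o$ is arbitrary, it suffices to show that the normalised $p_n(x,o)$ has a positive limit independent of $x$. The invariance of the limit then follows from $p_{n+1}=p_nP$, in which the sums are finite.

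\paragraph{The case $1\le\alpha\le2$.}
The law of $\tau$ under $\PP_o$ is aperiodic, with tail equivalent to $\kappa n^{-\alpha/2}$. The strong renewal theorem gives
\[
p_n(o,o)\sim\frac{\sin(\pi\alpha/2)}{\pi\kappa}\,n^{\alpha/2-1}\quad(1\le\alpha<2),\qquad p_n(o,o)\sim\frac1{\kappa\log n}\quad(\alpha=2).
\]
It requires no further hypothesis when the tail index is in $(\frac12,1)$ \cite{GL} or equal to $1$ \cite{Er}. The same is true for index $\frac12$ when the tail is equivalent to a pure power \cite[Sec.~1.3]{CD}. The chain is recurrent and $p_{n+1}(o,o)/p_n(o,o)\to1$, so Orey's theorem \cite{Or} gives $p_n(x,o)\sim p_n(o,o)$ for enterable $x$. From any other state the walk jumps to an enterable one after a geometric time, and the same conclusion follows.

\paragraph{The case $\alpha<1$.}
Now $[d]$ is regular, so all of Section~\ref{sec:faces} applies to the walk itself. We start from the identity
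\begin{equation}\label{eq:sum}
\sum_{k<n}p_k(x,o)=\EE_xa(S_n)-a(x).
\end{equation}
For $|x|\ge\delta\sqrt n$ this sum is at most $C_\delta n^{\alpha/2}$. Indeed, if $\alpha<0$ it is at most $-a(x)$. If $\alpha=0$, use Jensen's inequality and $\EE_x|S_n-x|\le C\sqrt n$. If $\alpha>0$, bound the sum by its value at $x=o$ and use the same two facts.

Let $M_n=\sup_xp_n(x,o)$, a nonincreasing sequence. Apply Lemma~\ref{lem:minor} with $\rho=\delta\sqrt n$ to the first $k$ steps, and average over $k\in[\rho^2,2\rho^2]$. All points of $D(x,\rho)$ have norm at least $\rho$, so
\[
M_n\le(1-c)M_{n-\lfloor2\delta^2n\rfloor}+C_\delta n^{\alpha/2-1},
\]
where $c$ does not depend on $\delta$. Choose $\delta$ with $(1-c)(1-2\delta^2)^{\alpha/2-1}<1$. By induction,
\begin{equation}\label{eq:sup}
M_n\le Cn^{\alpha/2-1}.
\end{equation}

Fix $x$. Put $A_n=n^{-\alpha/2}\EE_xa(S_n)$ if $\alpha\ne0$, and $A_n=\EE_xa(S_n)-c_1\log\sqrt n$ if $\alpha=0$. We claim that $A_n$ converges. For $\delta\in(0,1)$, let $T$ be the first time from $n$ on at which $|S|\ge\delta\sqrt n$. The difference $\EE_xa(S_T)-\EE_xa(S_n)$ is the expected number of visits to $o$ during $[n,T)$. Lemma~\ref{lem:occupation}(a) gives $\PP_x(T-n>k)\le Ce^{-ck/(\delta^2n)}$. By \eqref{eq:sup}, this difference is therefore at most
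\[
(\delta n+1)M_n+C\sum_{k>\delta n}e^{-ck/(\delta^2n)}M_{\lfloor k/2\rfloor}\le C\delta n^{\alpha/2}
\]
for large $n$. On the other hand, $S_T/\sqrt n$ converges in law, has norm at least $\delta$, and has bounded mean. Since $\alpha<1$, Proposition~\ref{prop:kernel} shows that the analogue of $A_n$ with $S_T$ in place of $S_n$ converges. Letting $\delta\to0$ proves the claim.

If $\alpha\ne0$, the limit $A$ is nonzero and has the sign of $\alpha$, by Fatou's lemma. Put $K=\alpha A/2$ in this case, and $K=c_1/2$ if $\alpha=0$. Then $K>0$, and \eqref{eq:sum} gives, for $t>1$,
\[
n^{-\alpha/2}\sum_{n\le k<tn}p_k(x,o)\to K\int_1^ts^{\alpha/2-1}\,ds.
\]
By Lemma~\ref{lem:harnack}(b) and \eqref{eq:sup}, for fixed $x'$ and large $n$, each term of the sum differs from $p_n(x',o)$ by at most $C(t-1)^{\gamma/2}n^{\alpha/2-1}$. Letting $t\downarrow1$, we get $n^{1-\alpha/2}p_n(x',o)\to K$ for every $x'$. \qed

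\subsection{Proof of Theorem~\ref{thm:contacts}}

For $\alpha<1$ the set $[d]$ is regular, and the result is Lemma~\ref{lem:ip}. Let $\alpha\ge1$. By recurrence we may start from $o$. Let $N_n$ be the number of visits to $o$ before time $n$. Theorem~\ref{thm:tail} and the classical limit theorems for renewal processes \cite[Chap.~8]{BGT} give
\[
\frac{N_n}{n^{\alpha/2}}\to\frac{\mathcal M_{\alpha/2}}{\kappa\,\Gamma(1-\alpha/2)}\quad(\alpha<2),\qquad
\frac{N_n\log n}{n}\to\frac1\kappa\quad(\alpha=2),\qquad
\frac{N_n}n\to\frac1{\EE_o\tau}\quad(\alpha>2),
\]
in law, in probability and almost surely, respectively. If $\alpha>1$, then $0<\mm(y_i=0)<\infty$ by \ref{A3} and \eqref{eq:mbound}. The law of large numbers gives $Z^i_n/N_n\to\mm(y_i=0)$ almost surely, which proves the result.

Let $\alpha=1$ and $r=\sqrt n$. The contacts made outside $B_r$ before time $n$ are covered by disjoint $(r/4)$-steps started outside $B_r$. The expected number of these steps is bounded, and each contains $O(r)$ contacts on average. So these contacts are $O(r)$ in mean.

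Let $Q$ be the number of visits to $\Gamma_r=\{y\in B_r:y_i=0\}$ before $\tau$. Summing \eqref{eq:green} and \eqref{eq:ruin} over dyadic annuli gives, for $y\in B_r$,
\[
\EE_yQ\le C(1+|y|)\Bigl(1+\log\frac{2r}{1+|y|}\Bigr).
\]
By the Markov property and \eqref{eq:mbound},
\[
\EE_oQ^2\le2\sum_{y\in\Gamma_r}\mm(y)\,\EE_yQ\le Cr.
\]
Let $Q_1,Q_2,\dots$ be the values of $Q$ in the successive excursions from $o$. For fixed $A$, Kolmogorov's inequality shows that $\max_{k\le Ar}|Q_1+\dots+Q_k-k\,\mm(\Gamma_r)|$ is $O(r)$ in probability. The number of visits to $\Gamma_r$ before time $n$ lies between the sums of the first $N_n-1$ and of the first $N_n$ terms, and $N_n/r$ is tight. Hence
\[
Z^i_n=N_n\,\mm(\Gamma_r)+O(\sqrt n)\quad\text{in probability}.
\]
We conclude by \eqref{eq:mlog}, since $\mathcal M_{1/2}$ has the law of $\sqrt2\,|\mathcal N|$. \qed

\section{Various examples}\label{sec:examples}

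\subsection{The quarter plane}\label{sec:plane}

A linear map which turns $\Sigma$ into the identity sends the quadrant to a wedge, whose opening is the denominator in \eqref{eq:alpha2}. The image of $v^i$ makes the angle $\theta_i$ with the inner normal, counted positively towards the vertex. Take polar coordinates $(\rho,\phi)$ with $\phi=0$ on the first face. The function $\rho^\alpha\cos(\alpha\phi-\theta_1)$ of \cite{VW}, or $\log\rho+\phi\tan\theta_1$ if $\theta_1+\theta_2=0$, is $W$-harmonic. This proves \eqref{eq:alpha2}.

For the simple random walk, $\tan\theta_i=-v^i_{3-i}/v^i_i$. The reflection $(1,1)$ on both axes, used with a drift in \cite{HR}, gives $\alpha=-1$. This walk is thus transient even without drift, and its Green function $G(x,o)$ is of order $1/|x|$. The example of the introduction, with the jump $(1,1)$ at the origin, has $\alpha=\frac4\pi\arctan\frac q{1-q}$. This gives the three orders announced there.

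\subsection{All five regimes in every dimension}

Let $\Sigma$ have diagonal entries $1$ and off-diagonal entries $\varrho\in(-\frac1{d-1},0)$. Let $\Rm$ have diagonal entries $1$ and off-diagonal entries $-s$, where $s>0$ and $(d-2)s<1$. The last condition is \ref{A4}. Up to positive factors, which do not affect $\alpha$, these matrices come from a walk: take a symmetric law $\mu$ charging all unit vectors, simple random walk jumps in the layers, and biased nearest-neighbour jumps on the faces. Put
\[
s_1=\frac1{d-1},\qquad s_2=\frac1{d-2-(d-1)\varrho},
\]
so that $s_1<s_2$ and $(d-2)s_2<1$.

Lemma~\ref{lem:test} with $\varphi(z)=\sum z_j$ shows that $\alpha-1$ has the sign of $s-s_1$. For $s>s_1$, let $t=s/((d-1)s-1)$, which exceeds $1$, and take $\varphi(z)=t(\sum z_j)^2-\sum z_j^2$. Then $v^i\cdot\nabla\varphi=0$ on $\{z_i=0\}$, and
\[
\LL\varphi=d\bigl(t(1+(d-1)\varrho)-1\bigr)
\]
has the sign of $s_2-s$. So $\alpha-2$ has the sign of $s-s_2$. As $s$ increases, the walk passes through the five regimes of Theorem~\ref{thm:contacts}, with transitions at $s_1$ and $s_2$.

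\subsection{Lindley recursion and mirror reflection}

Let $\xi_1,\xi_2,\dots$ be independent with law $\mu$, which we take aperiodic and charging all the vectors $\pm e_i$. Consider the two walks defined, coordinate by coordinate, by
\[
S^i_{n+1}=(S^i_n+\xi^i_{n+1})^+\qquad\text{and}\qquad S^i_{n+1}=|S^i_n+\xi^i_{n+1}|.
\]
Both satisfy \ref{A1}--\ref{A4} with a diagonal matrix $\Rm$, so they have the same exponent $\alpha<1$.

For the first walk, time reversal shows that $\PP_0(S_n=0)$ is the probability that the free walk stays in the nonpositive orthant for $n$ steps. By \cite{DW15,DW19} this is of order $n^{-p/2}$, where $p$ is the degree of the positive solution of $\LL u=0$ in the orthant which vanishes on the boundary. Comparing with Theorem~\ref{thm:llt} gives $\alpha=2-p$. In every dimension, the mirror-reflected walk is therefore recurrent if and only if $p\le2$, and it satisfies $\PP_x(S_n=y)\sim\mm_*(y)\,n^{-p/2}$.

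\end{document}
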